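\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\theta}{\vartheta}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}

\title[List edge coloring with few extra colors]{List Edge Coloring with a Polylogarithmic Number of Extra Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The List Edge Coloring Conjecture predicts that the edges of a graph of maximum degree $\Delta$ can be properly colored from arbitrary lists of size $\Delta+1$. Kahn used the Lov\'asz Local Lemma to show that lists of size $\Delta+o(\Delta)$ suffice, and Molloy and Reed reduced the error term to $O(\sqrt{\Delta}\log^4\Delta)$. We prove that for an $n$-vertex graph, lists of size $\Delta+O(\log^2 n)$ suffice. In fact, our bound depends only on $\Delta$ and on the number of different lists. If that number is polynomial in $\Delta$, then $O(\log^2\Delta)$ extra colors are enough, however large the graph is. The result extends to multigraphs, with the error term multiplied by the edge multiplicity. The proof reduces the problem to Galvin's kernel method for bipartite graphs without paying for fluctuations of order $\sqrt{\Delta}$. Its main new ingredient is a theorem, obtained by iterating the Local Lemma, which moves the weight of a weighted graph onto a bipartite subgraph while changing each weighted degree by only $O(\log\Delta)$.
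\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Edge colorings from lists}

Graphs in this paper are simple, multigraphs have no loops, and both are finite unless we say otherwise. The \emph{multiplicity} of a multigraph is the largest number of edges joining the same two vertices. A \emph{list assignment} $L$ gives each edge $e$ a set $L(e)$ of colors. A \emph{proper $L$-edge-coloring} selects a color from every list so that edges with a common endpoint get different colors. The \emph{list chromatic index} $\chi'_\ell(G)$ is the least $k$ such that a proper $L$-edge-coloring exists whenever all lists have size at least $k$. Restricting attention to identical lists gives the \emph{chromatic index} $\chi'(G)$.

By Vizing's theorem \cite{Viz64}, a multigraph of maximum degree $\Delta$ and multiplicity $\mu$ satisfies $\Delta\leq\chi'(G)\leq\Delta+\mu$. A central conjecture of graph coloring says that unequal lists make no difference.

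\begin{conj}[\textbf{List Edge Coloring Conjecture}; see \cite{JT95}]\label{conj}
Every multigraph $G$ satisfies $\chi'_\ell(G)=\chi'(G)$. In particular, $\chi'_\ell(G)\leq\Delta+1$ for every graph $G$ of maximum degree $\Delta$.
\end{conj}

Galvin \cite{Gal95} proved the conjecture for bipartite multigraphs. For general graphs, Kahn \cite{Kah96} proved that $\chi'_\ell(G)=\Delta+o(\Delta)$, and he later obtained an asymptotic result for multigraphs as well \cite{Kah00}. H\"aggkvist and Janssen \cite{HJ97} bounded the error term for graphs by $O(\Delta^{2/3}\sqrt{\log\Delta})$. The best general bound known to us is the following.

\begin{theo}[Molloy--Reed \cite{MR00}]\label{theo:MR}
If $G$ is a graph of maximum degree $\Delta\geq2$, then
\[
\chi'_\ell(G)\leq\Delta+O(\sqrt{\Delta}\,\log^4\Delta).
\]
\end{theo}

We are not aware of a bound below $\Delta+\sqrt\Delta$ even for the class of $n$-vertex graphs with $\Delta=\lfloor n/10\rfloor$. We show that the error term is at most polylogarithmic in the size of the graph.

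\begin{theo}\label{theo:simple}
If $G$ is a graph with $n$ vertices and maximum degree $\Delta\geq2$, then
\[
\chi'_\ell(G)\leq\Delta+O\big(\log^{3/2}\Delta\,\log^{1/2}n+\log n\big).
\]
In particular, $\chi'_\ell(G)\leq\Delta+O(\log^2n)$ and $\chi'_\ell(G)\leq\Delta+O(\log^3\Delta+\log n)$.
\end{theo}

When $n$ is polynomial in $\Delta$, this replaces the error term $\sqrt\Delta\log^4\Delta$ by $\log^2\Delta$. It improves the order of the error term in Theorem~\ref{theo:MR} throughout the range $n\leq\exp(\sqrt\Delta)$. Theorem~\ref{theo:simple} is the case $\mu=1$, $N=n^2$ of our main result, in which the number of vertices does not appear.

\begin{theo}[\textbf{Main theorem}]\label{theo:main}
There is an absolute constant $C$ with the following property. Let $N\geq\Delta\geq2$ and $\mu\geq1$ be integers, and let $G$ be a multigraph of maximum degree at most $\Delta$ and multiplicity at most $\mu$. Let $L$ be a list assignment in which every list intersects at most $N$ distinct lists, itself included. If
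\[
|L(e)|\geq\Delta+C\mu\big(\log^{3/2}\Delta\,\log^{1/2}N+\log N\big)\qquad\text{for every edge }e,
\]
then $G$ has a proper $L$-edge-coloring.
\end{theo}

Here equal lists are counted once, however many edges carry them. The factor $\mu$ cannot be omitted, since a triangle with all multiplicities equal to $\mu$ has chromatic index $\Delta+\mu$.

In a \emph{total coloring}, both vertices and edges are colored, and adjacent or incident objects get different colors. One can color the vertices greedily and then delete at most two colors from the list of each edge. Hence Theorem~\ref{theo:simple} gives:

\begin{corl}
Every graph with $n\geq2$ vertices and maximum degree $\Delta$ has a total coloring from arbitrary lists of size $\Delta+O(\log^2n)$.
\end{corl}

The usual compactness argument extends Theorem~\ref{theo:main} to infinite graphs, so we also have:

\begin{corl}\label{corl:few}
Let $G$ be a possibly infinite graph of maximum degree $\Delta$, where $2\leq\Delta<\infty$. If $L$ uses at most $\Delta^{O(1)}$ distinct lists, then lists of size $\Delta+O(\log^2\Delta)$ suffice for a proper $L$-edge-coloring.
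\end{corl}

Such list assignments occur in measurable combinatorics. Bernshteyn \cite[Theorem~1.3]{Ber19} considers Schreier graphs of group actions that factor onto the $[0;1]$-shift, with one list for each of $d$ generators. Combining Kahn's argument with a measurable Local Lemma, he finds measurable edge colorings from lists of size $d+o(d)$. That theorem was our starting point. Corollary~\ref{corl:few} shows that the underlying combinatorial problem needs only $d+O(\log^2d)$ colors.

\subsection{The Local Lemma and the square-root error term}

The proofs in \cite{Kah96,MR00} color the graph in many random rounds and use the Local Lemma to keep each round close to its expectation. Informally, such a procedure has two reasons to stop at $\sqrt\Delta$. Degrees and list sizes fluctuate by about $\sqrt\Delta$. Moreover, when $s$ edges remain at each vertex, the colors left at two adjacent vertices are nearly independent, so only about $s^2/\Delta$ of them are common to both.

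Galvin's theorem has no error term, which suggests a different plan. Split the edges into bipartite graphs $H_1,H_2,\ldots$, split the colors into classes, and color $H_i$ from the $i$-th class. Reductions to the bipartite case appear in \cite{HJ97} and, for ordinary edge colorings, in \cite{FJ20}. Carried out at random, this plan again loses $\sqrt\Delta$, in two places. The number of colors that a list has in a given class fluctuates by about $\sqrt\Delta$, and so do the degrees across a random bipartition. We remove both losses.

\subsection{Overview of the proof and the structure of the paper}

Section~\ref{sec:prelim} collects the probabilistic tools. The rest of the paper has three parts.

\subsubsection*{Lists of unequal sizes}
In Section~\ref{sec:ranks} we show that a bipartite multigraph can be colored from lists of sizes $\ell(e)+O(\log\Delta)$ provided that
\begin{equation}\label{eq:load}
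\sum_{e\ni v}\frac1{\ell(e)}\leq1\qquad\text{for every vertex }v.
\end{equation}
We combine Galvin's method with a rounding argument of the type introduced by Beck and Fiala \cite{BF81}. Borodin, Kostochka, and Woodall \cite{BKW97} proved a different local form of Galvin's theorem, which requires $|L(uv)|\geq\max\{\deg u,\deg v\}$. The advantage of \eqref{eq:load} is that it survives a splitting of the colors. If $\ell=\ell_1+\ell_2$ and a fraction $\ell_i(e)/\ell(e)$ of each edge $e$ is sent to the $i$-th part, then both parts satisfy \eqref{eq:load} fractionally, however much the $\ell_i$ fluctuate.

\subsubsection*{Balanced bipartitions}
The fractions just described ignore the requirement that the parts be bipartite. In Section~\ref{sec:bip} we prove that any weighted graph with bounded weights and comparable weighted degrees can be reweighted onto a bipartite subgraph, with each weighted degree changing by $O(\log\Delta)$. A random bipartition cannot achieve this. In a clique, for instance, the sizes of the two sides must agree up to $O(\log\Delta)$.

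\subsubsection*{Peeling off bipartite graphs}
In Section~\ref{sec:proof} we repeatedly remove a bipartite part together with about a quarter of the remaining colors. There are $O(\log\Delta)$ steps, and each wastes $O(\mu\sqrt{\log\Delta\log N})$ colors.

\subsubsection*{What remains open}
We do not prove Conjecture~\ref{conj}. Nor do we improve Theorem~\ref{theo:MR} as a function of $\Delta$ alone, because our bound is the weaker one when $N$ is enormous. The parameter $N$ enters only through the splitting of the colors in \S\ref{subsec:colors}, and it is natural to ask whether it can be removed. We also do not claim a measurable version of Corollary~\ref{corl:few}, since the rounding in Lemma~\ref{lemma:round} is not a local procedure.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural unless a base is shown. All constants implicit in $O(\cdot)$ are absolute. Throughout, we write
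\[
\lambda:=\log\Delta .
\]
We use the Local Lemma in the following form.

\begin{theo}[\textbf{Lov\'asz Local Lemma} \cite{EL75}; {\cite[Corollary~5.1.2]{AS}}]
Consider finitely many events, each determined by some subset of a family of independent random variables. Suppose that each event has probability at most $p$ and shares variables with at most $d$ other events. If $\mathrm{e}\,p(d+1)\leq1$, then with positive probability none of the events occurs.
\end{theo}

Chernoff's bound states that a binomial variable $X$ with mean $E$ satisfies
\[
\mathbb P[|X-E|>s]\leq2\exp(-s^2/(3E))\qquad\text{for }0<s\leq E.
\]
We need three more standard inequalities. For the first two see \cite[Chapter~2]{BLM13}, and for the third see \cite[Theorem~1.1]{RV13}.

\begin{lemma}\label{lemma:tails}
Let $\Delta\geq2$. Each of the following bounds holds with probability at least $1-\Delta^{-10}$.
\begin{enumerate}[label=\textup{(\roman*)}]
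\item \textup{(Hoeffding)} If $\xi_u$ are independent uniform signs and $a_u\in\R$, then
\[
\Big|\sum_ua_u\xi_u\Big|=O\Big(\big(\lambda\textstyle\sum_ua_u^2\big)^{1/2}\Big).
\]
\item \textup{(Bernstein)} If $X_u$ are independent, have mean zero, satisfy $|X_u|\leq M$, and have total variance at most $W$, then $|\sum_uX_u|=O(\sqrt{W\lambda}+M\lambda)$.
\item \textup{(Hanson--Wright)} If $\xi_u$ are independent uniform signs and $(a_{uw})$ is a real matrix with zero diagonal, then
\[
\Big|\sum_{u,w}a_{uw}\xi_u\xi_w\Big|=O\Big(\lambda\big(\textstyle\sum_{u,w}a_{uw}^2\big)^{1/2}\Big).
\]
\end{enumerate}
\end{lemma}

A map $\sigma$ from the vertices to $\{\pm1\}$ is called a \emph{bipartition}. An edge $uv$ \emph{crosses} $\sigma$ if $\sigma(u)\neq\sigma(v)$. Finally, a greedy algorithm colors the edges of a multigraph of maximum degree $\Delta$ from any lists of size $2\Delta-1$.

\section{Galvin's method for lists of unequal sizes}\label{sec:ranks}

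The next lemma is the core of Galvin's proof \cite{Gal95}. Its short proof is recalled in Appendix~\ref{app}.

\begin{lemma}[\textbf{Kernel lemma}]\label{lemma:kernel}
Let $H$ be a bipartite multigraph, and suppose that each vertex linearly orders its incident edges. For an endpoint $v$ of an edge $e$, let $p_v(e)$ be the number of edges preceding $e$ in the order at $v$. If $|L(e)|>p_u(e)+p_v(e)$ for every edge $e=uv$, then $H$ has a proper $L$-edge-coloring.
\end{lemma}

We will obtain suitable orders by rounding fractional ones. Lemma~\ref{lemma:round} is a variant of known results. It uses the dimension count of Beck and Fiala \cite{BF81} together with the grouping of consecutive variables found in \cite{KK82,Boh90}.

\begin{lemma}[\textbf{Rounding along chains}]\label{lemma:round}
Let $\Omega$ be a finite set partitioned into \emph{groups}, and let $z\colon\Omega\to[0,1]$ have sum $1$ on each group. Suppose we are given some linearly ordered subsets of $\Omega$, called \emph{chains}. Assume that each chain has at most $M$ elements, where $M\geq1$, and that each element lies in at most two chains. Then there is a set $Z\subseteq\Omega$ with exactly one element in each group such that every initial segment $I$ of every chain satisfies
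\[
\Big||Z\cap I|-\sum_{\omega\in I}z(\omega)\Big|\leq15(\log_2M+1).
\]
\end{lemma}

\begin{proof}
We change $z$ step by step. An element is \emph{floating} if its current value lies strictly between $0$ and $1$. Only floating elements are ever changed.

Each chain carries a family of \emph{blocks}. To build the blocks of a chain with $f$ floating elements, list these elements in order. Cut the list into $\lfloor f/16\rfloor$ consecutive blocks of size $16$, followed by a remainder of size at most $15$. We do this at the start. We do it again, discarding the old blocks, whenever the number of floating elements in the chain falls to at most half of its value at the previous rebuilding. Thus a chain that currently has $f$ floating elements has at most $f/8$ blocks. The rebuildings divide the time during which the chain has floating elements into at most $\log_2M+1$ periods.

Suppose there are $F>0$ floating elements in total. Then there are at most $2F/8=F/4$ blocks. A group that contains a floating element contains at least two, so there are at most $F/2$ such groups. Since $F/4+F/2<F$, some nonzero vector supported on the floating elements has sum zero on every group and every block. Add to $z$ the largest positive multiple of this vector that keeps $z$ in $[0,1]^\Omega$. At least one element stops floating. After finitely many steps, $z$ is the indicator function of a set $Z$ with one element in each group.

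During one period of a chain, the sums over its blocks are constant. The sum over an initial segment can therefore change only through the elements of one partially covered block, or through those of the remainder. There are at most $15$ such elements, so the net change during the period is at most $15$.
\end{proof}

\begin{prop}[\textbf{Fractional decompositions suffice}]\label{prop:frac}
Let $G$ be a multigraph of maximum degree at most $\Delta$, where $\Delta\geq2$, and set $R:=15(2\log_2\Delta+1)$. Let $\sigma_1,\ldots,\sigma_q$ be bipartitions, and let $x_1(e),\ldots,x_{q+1}(e)\geq0$ have sum $1$ for each edge $e$. For $i\leq q$, let $\delta_i\geq0$ and $\ell_i(e)\in\{1,\ldots,\Delta\}$. Suppose that for all $i\leq q$:
\begin{itemize}
\item[--] $x_i(e)=0$ unless $e$ crosses $\sigma_i$;
\item[--] $\sum_{e\ni v}x_i(e)/\ell_i(e)\leq1+\delta_i$ for every vertex $v$.
\end{itemize}
Then the edges of $G$ can be partitioned into multigraphs $H_1,\ldots,H_{q+1}$ such that:
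\begin{enumerate}[label=\textup{(\roman*)}]
\item for $i\leq q$, the multigraph $H_i$ is properly edge-colorable from any lists in which each edge $e$ has at least $(1+\delta_i)(\ell_i(e)+1)+2R$ colors;
\item the degree of each vertex $v$ in $H_{q+1}$ is at most $\sum_{e\ni v}x_{q+1}(e)+R$.
\end{enumerate}
\end{prop}

\begin{proof}
We apply Lemma~\ref{lemma:round} with one group for each edge $e$. The group contains an element $(e,q+1)$ of value $x_{q+1}(e)$. For each $i\leq q$ such that $e$ crosses $\sigma_i$, it also contains the elements $(e,i,r)$ with $1\leq r\leq\ell_i(e)$, each of value $x_i(e)/\ell_i(e)$. If $e=uv$ with $\sigma_i(u)=1$ and $\sigma_i(v)=-1$, then we say that $(e,i,r)$ has \emph{rank} $r$ at $u$ and rank $\ell_i(e)+1-r$ at $v$.

For each vertex $v$ and each $i\leq q$, form a chain from the elements $(e,i,r)$ with $e\ni v$. Order it by rank at $v$, breaking ties arbitrarily. Form one more chain for $v$ from the elements $(e,q+1)$ with $e\ni v$, in any order. Every element lies in two chains, and every chain has at most $\Delta^2$ elements. Let $Z$ be given by Lemma~\ref{lemma:round}, and put $e$ in $H_i$ if its element of $Z$ has second coordinate $i$. Statement (ii) follows at once.

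Fix $i\leq q$. The multigraph $H_i$ is bipartite, and the chains order its edges at each vertex. In the chain of $(v,i)$, the elements of rank at most $s$ form an initial segment of total value
\[
\sum_{e\ni v}\frac{x_i(e)}{\ell_i(e)}\min\{s,\ell_i(e)\}\leq(1+\delta_i)s.
\]
So an edge $e$ of $H_i$ whose chosen element has rank $s$ at $v$ satisfies $p_v(e)\leq(1+\delta_i)s+R-1$. The two ranks of that element add up to $\ell_i(e)+1$. Hence (i) follows from Lemma~\ref{lemma:kernel}.
\end{proof}

\section{Balanced bipartitions}\label{sec:bip}

\subsection{The statement of the theorem}

Weights on the edges of a graph are written as symmetric arrays, such as $y_{uv}=y_{vu}$. They are zero when $uv$ is not an edge, and in particular when $u=v$.

\begin{theo}[\textbf{Balanced bipartitions}]\label{theo:bip}
There is an absolute constant $C_0$ with the following property. Let $\Delta\geq C_0$ and $D\geq C_0\lambda$. Let $G$ be a graph of maximum degree at most $\Delta$, with edge weights $y$ and $h$ satisfying
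\[
|h_{uv}|\leq y_{uv}\leq1\qquad\text{and}\qquad D/4\leq b(v):=\sum_uy_{uv}\leq D
\]
for all $u$, $v$. Then there are a bipartition $\sigma$ and edge weights $\theta_{uv}\in[0,3]$, vanishing on the edges that do not cross $\sigma$, such that every vertex $v$ satisfies
\begin{align}
\Big|\sum_uy_{uv}(\theta_{uv}-1)\Big|&=O(\lambda),\label{eq:first}\\
\Big|\sum_uh_{uv}(\theta_{uv}-1)\Big|&=O(\sqrt{D\lambda}).\label{eq:second}
\end{align}
\end{theo}

The substance is in \eqref{eq:first}. The weaker bound \eqref{eq:second} will be applied to a term that carries a small coefficient.

\subsection{Outline of the proof}

Let $V$ be the vertex set, and let $T$ be the averaging operator on $\R^V$ given by
\[
(Tf)(v):=\sum_uT_{vu}f(u),\qquad T_{vu}:=y_{vu}/b(v).
\]
The rows of $T$ have sum $1$, its diagonal is zero, and its entries are at most $4/D$. Set
\[
\epsilon:=\lambda/D.
\]

The obvious choice $\theta_{uv}=1-\sigma(u)\sigma(v)$ makes an error of $-\sigma(v)b(v)(T\sigma)(v)$ at $v$, which is typically of order $\sqrt D$. A small flow along the edges can cancel this error if $T\sigma$ is very close to $(I-T)\phi$ for a small function $\phi$. We therefore look for a sign vector $\sigma$ that is almost of the form $(I-T)\psi$.

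We start with random signs and subtract their local averages. This gives a vector of the right form whose entries are nearly signs. We round it at random, subtract the local averages of the rounding error, and repeat. The rounding errors become smaller each time. The underlying phenomenon, that a product of two sparse matrices can have much smaller discrepancy than random signs would suggest, is familiar from factorization-norm bounds \cite{MNT20}. Here we need bounds independent of $|V|$, as well as control of a quadratic expression, so we argue directly.

\subsection{Choosing the signs}

\begin{lemma}\label{lemma:signs}
Under the hypotheses of Theorem~\ref{theo:bip}, there are $\sigma\colon V\to\{\pm1\}$ and $\phi\colon V\to\R$ such that for every $v\in V$:
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} $|\phi(v)|=O(\sqrt\epsilon)$ and $|\phi(v)|\leq1/4$;
\item\label{S2} $|(T\sigma)(v)-((I-T)\phi)(v)|=O(\epsilon)$;
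\item\label{S3} both $|\sum_uy_{uv}\sigma(u)|$ and $|\sum_uh_{uv}\sigma(u)|$ are $O(\sqrt{D\lambda})$;
\item\label{S4} $|\sum_uy_{uv}\sigma(u)\phi(u)|=O(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A\geq1$ be an absolute constant that is large compared with the constants in Lemma~\ref{lemma:tails}. Put
\[
\kappa_j:=2^{-j}A\sqrt\epsilon,
\]
and let $J\geq0$ be the largest integer with $\kappa_J\geq A\epsilon$. Then $\kappa_J<2A\epsilon$. Since $\epsilon\leq1/C_0$, we may choose $C_0$ so that $\kappa_0\leq1/8$.

We construct vectors $x_j\in[-1,1]^V$ and $\xi_j\in\{\pm1\}^V$ for $0\leq j\leq J$, starting with $x_0:=0$. Their difference $r_j:=\xi_j-x_j$ will satisfy
\begin{equation}\label{eq:Tr}
\|Tr_j\|_\infty\leq\kappa_j,
\end{equation}
and for $j<J$ we will set
\begin{equation}\label{eq:next}
x_{j+1}:=\frac{\xi_j-Tr_j}{1+\kappa_j}=\frac{x_j+(I-T)r_j}{1+\kappa_j}.
\end{equation}
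By \eqref{eq:Tr}, this vector lies in $[-1,1]^V$ and satisfies
\begin{equation}\label{eq:close}
\|x_{j+1}-\xi_j\|_\infty\leq2\kappa_j=4\kappa_{j+1}.
\end{equation}

On Step $j$, the outcomes of the earlier steps are fixed. We choose the signs $\xi_j(u)$ independently with means $x_j(u)$. For each vertex $v$ we impose at most $\Delta^2+3$ conditions. Each condition fails with probability at most $\Delta^{-10}$ and involves only signs within distance $2$ of $v$. The event that some condition at $v$ fails thus has probability at most $2\Delta^{-8}$, and it shares variables with fewer than $2\Delta^4$ other such events. By the Local Lemma, all conditions can be met simultaneously. We now list them.

\smallskip
\textsc{Step $0$.} Here $r_0=\xi_0$ consists of uniform signs. Since $\sum_uy_{uv}^2\leq D$, Hoeffding's inequality lets us require
\begin{equation}\label{eq:lin0}
\Big|\sum_uy_{uv}\xi_0(u)\Big|=O(\sqrt{D\lambda})\qquad\text{and}\qquad\Big|\sum_uh_{uv}\xi_0(u)\Big|=O(\sqrt{D\lambda}).
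\end{equation}
As $b(v)\geq D/4$ and $A$ is large, this gives \eqref{eq:Tr} for $j=0$.

Define
\[
c_{vw}:=\sum_uy_{vu}\,\xi_0(u)\,T_{uw}\qquad\text{and}\qquad P_{vw}:=\sum_uy_{vu}T_{uw}.
\]
For every $f\in\R^V$, we have
\begin{equation}\label{eq:c}
\sum_wc_{vw}f(w)=\sum_uy_{vu}\,\xi_0(u)\,(Tf)(u).
\end{equation}
Note that $P_{vw}\leq4$ and $\sum_wP_{vw}=b(v)\leq D$. Also, $\sum_u(y_{vu}T_{uw})^2\leq4P_{vw}/D$. Hoeffding's inequality lets us require $|c_{vw}|=O(\sqrt{\epsilon P_{vw}})$ for each of the at most $\Delta^2$ vertices $w$ with $P_{vw}>0$. For all other $w$ we have $c_{vw}=0$. Consequently,
\begin{equation}\label{eq:cbound}
\max_w|c_{vw}|=O(\sqrt\epsilon)\qquad\text{and}\qquad\sum_wc_{vw}^2=O(\lambda).
\end{equation}

Finally, $\sum_wc_{vw}\xi_0(w)$ is a quadratic form in $\xi_0$ with coefficients $y_{vu}T_{uw}$. Its diagonal is zero, and the squares of its coefficients add up to at most $D\cdot4/D=4$. The Hanson--Wright inequality lets us require
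\begin{equation}\label{eq:quad0}
\Big|\sum_wc_{vw}r_0(w)\Big|=O(\lambda).
\end{equation}

\smallskip
\textsc{Step $j$, where $1\leq j\leq J$.} By \eqref{eq:close}, the event $\xi_j(u)\neq\xi_{j-1}(u)$ has probability at most $2\kappa_j$. The variables $r_j(u)$ are independent, have mean zero, are bounded by $2$, and have variance $1-x_j(u)^2\leq8\kappa_j$. We apply Bernstein's inequality three times, using that $\kappa_j\geq A\epsilon$.

First, the summands of $(Tr_j)(v)$ are bounded by $8/D$ and have total variance at most $32\kappa_j/D$. So we may require $|(Tr_j)(v)|=O(\sqrt{\kappa_j\epsilon}+\epsilon)$. The implied constant does not depend on $A$, so for large $A$ this gives \eqref{eq:Tr}.

Second, the sum $\sum_uy_{uv}|\xi_j(u)-\xi_{j-1}(u)|$ has mean and variance $O(\kappa_jD)$, and its summands are bounded by $2$. Since $\kappa_jD\geq\lambda$, we may require
\begin{equation}\label{eq:flips}
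\sum_uy_{uv}\,|\xi_j(u)-\xi_{j-1}(u)|=O(\kappa_jD).
\end{equation}

Third, by \eqref{eq:cbound}, we may require
\begin{equation}\label{eq:quadj}
\Big|\sum_wc_{vw}r_j(w)\Big|=O\big(\sqrt{\kappa_j\lambda\cdot\lambda}+\sqrt\epsilon\,\lambda\big)=O(\lambda\sqrt{\kappa_j}).
\end{equation}

\smallskip
\textsc{Verification.} Unwinding \eqref{eq:next} gives
\[
x_J=(I-T)\sum_{j<J}\gamma_jr_j,\qquad\text{where}\qquad\gamma_j:=\prod_{i=j}^{J-1}(1+\kappa_i)^{-1}\in(0,1].
\]
Define
\[
\sigma:=\xi_J=x_J+r_J\qquad\text{and}\qquad\phi:=\sum_{j<J}\gamma_jTr_j.
\]
By \eqref{eq:Tr}, we have $\|\phi\|_\infty\leq2\kappa_0$, which is \ref{S1}. Since $T$ commutes with $I-T$, we have $T\sigma=(I-T)\phi+Tr_J$. Now \ref{S2} follows from $\|Tr_J\|_\infty\leq\kappa_J<2A\epsilon$.

Summing \eqref{eq:flips} over $j$ yields
\begin{equation}\label{eq:allflips}
\sum_uy_{uv}\,|\sigma(u)-\xi_0(u)|=O(\kappa_0D)=O(\sqrt{D\lambda}).
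\end{equation}
Together with \eqref{eq:lin0} and $|h_{uv}|\leq y_{uv}$, this proves \ref{S3}.

By \eqref{eq:allflips} and \ref{S1}, replacing $\sigma$ with $\xi_0$ in the sum in \ref{S4} changes it by $O(\sqrt{D\lambda}\cdot\sqrt\epsilon)=O(\lambda)$. By \eqref{eq:c}, \eqref{eq:quad0}, and \eqref{eq:quadj},
\[
\Big|\sum_uy_{uv}\,\xi_0(u)\phi(u)\Big|=\Big|\sum_{j<J}\gamma_j\sum_wc_{vw}r_j(w)\Big|=O\Big(\lambda+\lambda\sum_{j\geq1}\sqrt{\kappa_j}\Big)=O(\lambda).
\]
This proves \ref{S4}.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{theo:bip}}

Take $\sigma$ and $\phi$ from Lemma~\ref{lemma:signs}. For each edge $uv$, let
\[
\theta_{uv}:=\big(1-\sigma(u)\sigma(v)\big)\big(1+\sigma(u)\phi(u)+\sigma(v)\phi(v)\big).
\]
This expression is symmetric and vanishes unless $uv$ crosses $\sigma$. It lies in $[0,3]$ by \ref{S1}. Expanding it gives
\begin{equation}\label{eq:theta}
\theta_{uv}-1=-\sigma(u)\sigma(v)+\big(\sigma(v)-\sigma(u)\big)\big(\phi(v)-\phi(u)\big).
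\end{equation}
Multiply by $y_{uv}$ and sum over $u$:
\[
\sum_uy_{uv}(\theta_{uv}-1)=\sigma(v)b(v)\big((I-T)\phi-T\sigma\big)(v)-\phi(v)\sum_uy_{uv}\sigma(u)+\sum_uy_{uv}\sigma(u)\phi(u).
\]
The first term on the right is $O(D\epsilon)=O(\lambda)$ by \ref{S2}. The second is $O(\sqrt\epsilon\sqrt{D\lambda})=O(\lambda)$ by \ref{S1} and \ref{S3}. The third is $O(\lambda)$ by \ref{S4}. This proves \eqref{eq:first}.

Now multiply \eqref{eq:theta} by $h_{uv}$ and sum over $u$. The first term contributes $O(\sqrt{D\lambda})$ by \ref{S3}. The second contributes $O(D\sqrt\epsilon)=O(\sqrt{D\lambda})$ by \ref{S1}. This proves \eqref{eq:second}. \qed

\section{Proof of Theorem~\ref{theo:main}}\label{sec:proof}

\subsection{Parameters and reductions}

We choose a large absolute constant $A_1$, then $A_2$ large compared with $A_1$, and finally $C$ large compared with both. In \S\S\ref{subsec:colors}--\ref{subsec:finish}, the constants implicit in $O(\cdot)$ do not depend on $A_1$, $A_2$, or $C$. Set
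\[
\nu:=\log N,\qquad Q:=\mu\sqrt{\lambda\nu},\qquad K:=\lceil A_1Q\rceil,\qquad D_*:=A_2\mu\nu.
\]
Since $\lambda\leq\nu$, we have $\lambda\leq Q\leq D_*/A_2$ and $K\leq D_*$.

If $\Delta\leq2D_*$, then all lists have size at least $2\Delta$, and we color greedily. So assume $\Delta>2D_*$. In particular, $\Delta$ exceeds any prescribed absolute constant. Let
\[
D_i:=(3/4)^{i-1}\Delta,
\]
and let $q$ be the largest integer with $D_{q+1}\geq D_*$. Then $1\leq q\leq\log_{4/3}\Delta$ and $D_{q+1}<4D_*/3$. Put
\[
K':=\lceil4D_{q+1}\rceil\qquad\text{and}\qquad k:=\Delta+qK+K'.
\]
For large $C$, we have $k\leq\Delta+C\mu(\lambda^{3/2}\nu^{1/2}+\nu)$.

Replace each list by a subset of size exactly $k$, using the same subset for equal lists. Every list still intersects at most $N$ distinct lists.

We may also assume that $G$ is $\Delta$-regular. If it is not, add a disjoint copy of $G$, join each vertex of degree less than $\Delta$ to its copy by one edge, and repeat. The multiplicity stays at most $\mu$. Give all the new edges a single list consisting of $k$ new colors.

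\subsection{Splitting the colors}\label{subsec:colors}

Define
\[
E_i:=D_i/4+K\quad(i\leq q)\qquad\text{and}\qquad E_{q+1}:=D_{q+1}+K'.
\]
Since $D_i/4=D_i-D_{i+1}$, these numbers add up to $k$. They satisfy $D_i/4\leq E_i\leq6D_i$.

Put each color in one of $q+1$ classes independently, choosing class $i$ with probability $E_i/k$. Let $L_i(e)$ be the part of $L(e)$ in class $i$. As $D_i\geq A_2\nu$, Chernoff's bound shows that the inequality
\begin{equation}\label{eq:classes}
\big||L_i(e)|-E_i\big|\leq10\sqrt{D_i\nu}
\end{equation}
fails with probability at most $2N^{-5}$. For each distinct list, consider the event that \eqref{eq:classes} fails for some $i$. This event has probability at most $2N^{-4}$, because $q+1\leq N$. It shares variables with fewer than $N$ other such events. By the Local Lemma, we can fix the classes so that \eqref{eq:classes} holds for all $e$ and $i$.

Define integers
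\[
\ell_i(e):=|L_i(e)|-K\quad(i\leq q),\qquad\ell_{q+1}(e):=|L_{q+1}(e)|-K',\qquad t_i(e):=\sum_{j=i}^{q+1}\ell_j(e).
\]
Then $t_1(e)=\Delta$. By \eqref{eq:classes} and the geometric decay of the $D_j$,
\[
t_i(e)=D_i+O(\sqrt{D_i\nu})\quad(i\leq q+1)\qquad\text{and}\qquad\ell_i(e)=D_i/4+O(\sqrt{D_i\nu})\quad(i\leq q).
\]
Since $\nu/D_i\leq1/A_2$, it follows that
\begin{equation}\label{eq:rough}
0.9D_i\leq t_i(e)\leq1.1D_i\quad(i\leq q+1)\qquad\text{and}\qquad\frac15\leq\frac{\ell_i(e)}{t_i(e)}\leq\frac13\quad(i\leq q).
\end{equation}
For $i\leq q$, we can also write
\begin{equation}\label{eq:ratio}
\frac{\ell_i(e)}{t_{i+1}(e)}=\frac13+\eta_i\,g_i(e),\qquad\text{where }|g_i(e)|\leq1\text{ and }0<\eta_i=O\big(\sqrt{\nu/D_i}\big).
\end{equation}

\subsection{Splitting the edges}\label{subsec:edges}

\begin{lemma}\label{lemma:peel}
There are bipartitions $\sigma_1,\ldots,\sigma_q$ and numbers $x_1(e),\ldots,x_{q+1}(e)\geq0$ with sum $1$ for each edge $e$, such that:
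\begin{enumerate}[label=\textup{(\roman*)}]
\item for $i\leq q$, we have $x_i(e)=0$ unless $e$ crosses $\sigma_i$;
\item for $i\leq q$ and every vertex $v$, we have $\sum_{e\ni v}x_i(e)/\ell_i(e)\leq1+O(Q/D_i)$;
\item for every vertex $v$, we have $\sum_{e\ni v}x_{q+1}(e)\leq1.5D_{q+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_i(e)\in[0,1]$ denote the fraction of $e$ not yet assigned before step $i$, so that $w_1(e)=1$. Define
\[
\rho_i(v):=\sum_{e\ni v}\frac{w_i(e)}{t_i(e)}.
\]
Since $G$ is $\Delta$-regular, $\rho_1(v)=1$. We maintain the bound
\begin{equation}\label{eq:inv}
|\rho_i(v)-1|\leq BQ/D_i\qquad\text{for all }v,
\end{equation}
where $B$ is an absolute constant determined below, independently of $A_1$ and $A_2$. Since $Q/D_i\leq1/A_2$, the bound \eqref{eq:inv} implies $0.9\leq\rho_i(v)\leq1.1$.

Let $i\leq q$, and suppose $w_i$ satisfies \eqref{eq:inv}. Put $D:=D_i/\mu$, so that $D\geq A_2\lambda$. On the simple graph underlying $G$, define
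\[
y_{uv}:=\frac D2\sum_{e=uv}\frac{w_i(e)}{t_i(e)}\qquad\text{and}\qquad h_{uv}:=\frac D2\sum_{e=uv}\frac{w_i(e)}{t_i(e)}\,g_i(e),
\]
where the sums run over the at most $\mu$ edges joining $u$ and $v$. By \eqref{eq:rough}, we have $|h_{uv}|\leq y_{uv}\leq1$. Also, $\sum_uy_{uv}=D\rho_i(v)/2\in[D/4,D]$. So Theorem~\ref{theo:bip} gives a bipartition $\sigma_i$ and weights $\theta$. Write $\theta_e:=\theta_{uv}$ when $e$ joins $u$ and $v$. From \eqref{eq:first} and \eqref{eq:second}, every vertex $v$ satisfies
\begin{align}
\Big|\sum_{e\ni v}\frac{w_i(e)}{t_i(e)}(\theta_e-1)\Big|&=O\Big(\frac{\mu\lambda}{D_i}\Big)=O\Big(\frac Q{D_i}\Big),\label{eq:errA}\\
\eta_i\,\Big|\sum_{e\ni v}\frac{w_i(e)}{t_i(e)}\,g_i(e)(\theta_e-1)\Big|&=O\Big(\sqrt{\frac\nu{D_i}}\cdot\sqrt{\frac{\mu\lambda}{D_i}}\Big)=O\Big(\frac Q{D_i}\Big).\label{eq:errB}
\end{align}

Set
\[
x_i(e):=\theta_e\,\frac{\ell_i(e)}{t_i(e)}\,w_i(e)\qquad\text{and}\qquad w_{i+1}(e):=w_i(e)-x_i(e).
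\]
Since $0\leq\theta_e\leq3$, \eqref{eq:rough} gives $0\leq x_i(e)\leq w_i(e)$. Statement (i) holds by the choice of $\theta$. By \eqref{eq:errA},
\[
\sum_{e\ni v}\frac{x_i(e)}{\ell_i(e)}=\sum_{e\ni v}\frac{w_i(e)}{t_i(e)}\,\theta_e=\rho_i(v)+O(Q/D_i),
\]
and together with \eqref{eq:inv} this proves (ii).

It remains to recover \eqref{eq:inv} for $i+1$. Using $t_i=\ell_i+t_{i+1}$, we compute
\[
\frac{w_{i+1}(e)}{t_{i+1}(e)}=\frac{w_i(e)}{t_i(e)}\Big(1-(\theta_e-1)\frac{\ell_i(e)}{t_{i+1}(e)}\Big).
\]
Sum over $e\ni v$ and substitute \eqref{eq:ratio}. By \eqref{eq:errA} and \eqref{eq:errB},
\[
|\rho_{i+1}(v)-\rho_i(v)|\leq B_0Q/D_i
\]
for an absolute constant $B_0$ that does not depend on $B$. With $B:=3B_0$, we obtain
\[
|\rho_{i+1}(v)-1|\leq4B_0Q/D_i=BQ/D_{i+1},
\]
as required.

After $q$ steps, let $x_{q+1}:=w_{q+1}$. By \eqref{eq:rough} and \eqref{eq:inv},
\[
\sum_{e\ni v}x_{q+1}(e)\leq1.1D_{q+1}\,\rho_{q+1}(v)\leq1.21D_{q+1},
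\]
which proves (iii).
\end{proof}

\subsection{Completing the proof}\label{subsec:finish}

By \eqref{eq:rough}, for $i\leq q$ the numbers $\ell_i(e)$ are positive integers with $\ell_i(e)+1\leq D_i\leq\Delta$. So Lemma~\ref{lemma:peel} allows us to apply Proposition~\ref{prop:frac} with $\delta_i=O(Q/D_i)$ and $R=O(\lambda)=O(Q)$. Let $H_1,\ldots,H_{q+1}$ be the resulting partition of the edges.

For $i\leq q$ and every edge $e$,
\[
(1+\delta_i)(\ell_i(e)+1)+2R=\ell_i(e)+O(Q)\leq\ell_i(e)+K=|L_i(e)|,
\]
provided that $A_1$ is large enough. Thus $H_i$ has a proper $L_i$-edge-coloring.

The multigraph $H_{q+1}$ has maximum degree at most $1.5D_{q+1}+R$. This is at most $2D_{q+1}$, because $D_{q+1}\geq A_2\lambda$. On the other hand,
\[
|L_{q+1}(e)|=t_{q+1}(e)+K'\geq4D_{q+1},
\]
so $H_{q+1}$ can be colored greedily from the lists $L_{q+1}$.

These $q+1$ colorings use disjoint classes of colors. Their union is therefore a proper $L$-edge-coloring of $G$. \qed

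\appendix

\section{Proof of Lemma~\ref{lemma:kernel}}\label{app}

The argument is Galvin's \cite{Gal95}. It relies on the Gale--Shapley theorem \cite{GS62}, in the following form. Suppose each vertex of a bipartite multigraph linearly orders its incident edges. Then there is a matching $M$ such that every edge outside $M$ is preceded, at one of its endpoints, by an edge of $M$.

We may assume that the lists are finite. Process the colors one at a time, maintaining the following property. For every uncolored edge $e=uv$, the number of unprocessed colors in $L(e)$ exceeds the number of uncolored edges preceding $e$ at $u$ plus the number of uncolored edges preceding $e$ at $v$. Initially, this is the hypothesis of the lemma.

To process a color $c$, apply the Gale--Shapley theorem to the uncolored edges whose lists contain $c$. Give the color $c$ to the edges of the resulting matching. An edge that loses $c$ and stays uncolored also loses at least one uncolored predecessor, so the property is preserved. When all colors have been processed, the property forces every edge to be colored. Each color was given to a matching, so the coloring is proper. \qed

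\end{document}
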